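\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\mcl}{\mathcal}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathbf d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Selection by small noise for nonconservative transport systems\\ and submodular mean field games without a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
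\maketitle

\begin{abstract}
We study nonconservative transport systems, with any number of variables and unknowns, in the order-preserving regime where Lions and Seeger built a minimal and a maximal weak solution. We prove that exactly one coordinate-wise increasing function solves the system in the sense of Vol'pert. It is the vanishing viscosity limit, for large data and after shocks form, and the limit does not depend on the diffusion matrix. The proof rests on a comparison principle for discontinuous sub and supersolutions that needs neither a conservation law nor a potential, and that also holds on the space of probability measures. As a consequence, for submodular mean field games and generic initial distributions, the open-loop $N$-player equilibria and the equilibria with vanishing common noise converge to one and the same mean field equilibrium. The game is not assumed to be potential.
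\end{abstract}

\tableofcontents

\section{Introduction}

We address two related selection problems. The first concerns the terminal value problem
\begin{equation}\label{NTE}
\del_t u+f(t,x,u)\cdot\nabla u+g(t,x,u)=0\quad\text{in }(0,T)\times\RR^d,\qquad u(T,\cdot)=u_T,
\end{equation}
where $u$ and $g$ take values in $\RR^m$ and $f$ in $\RR^d$. Master equations of mean field games (MFG) with finitely many states have this form \cite{BLL}. The equilibria of the game are then the solutions of the characteristic system
\begin{equation}\label{chars}
\dot X_s=f(s,X_s,U_s),\quad X_t=x,\qquad -\dot U_s=g(s,X_s,U_s),\quad U_T=u_T(X_T).
\end{equation}
On long time intervals \eqref{chars} may have several solutions. Shocks then appear in \eqref{NTE}, and the product $f\cdot\nabla u$ loses its meaning. The question is whether the solutions of
\begin{equation}\label{visc}
\del_t u^\eps+f(t,x,u^\eps)\cdot\nabla u^\eps+g(t,x,u^\eps)+\eps\operatorname{tr}[\sigma\sigma^T(t,x)\nabla^2u^\eps]=0
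\end{equation}
converge as $\eps\to0$, and thereby single out an equilibrium.

The second problem concerns games with a continuum of states. Open-loop Nash equilibria of the $N$-player game satisfy a Pontryagin system of the form
\begin{equation}\label{Nplayer}
dX^j_t=F(X^j_t,Y^j_t)dt+\sqrt2\,dB^j_t,\qquad
Y^j_t=\EE\Big[Q(X^j_T,\mu^{N,-j}_T)+\int_t^TP(X^j_s,Y^j_s,\mu^{N,-j}_s)ds\,\Big|\,\mcl F_t\Big],
\end{equation}
where $\mu^{N,-j}$ is the empirical measure of the players other than $j$. Its mean field counterpart with a common noise $W$ is
\begin{equation}\label{MFG}
dX_t=F(X_t,Y_t)dt+\sqrt2\,dB_t+\sqrt{2\eps}\,\sigma dW_t,\qquad
Y_t=\EE\Big[Q(X_T,\mu_T)+\int_t^TP(X_s,Y_s,\mu_s)ds\,\Big|\,\mcl G_t\Big],
\end{equation}
where $\mu_t$ is the law of $X_t$ given the common information. When $\eps=0$ there are in general many solutions, and one asks which of them is obtained as $N\to\infty$ or $\eps\to0$.

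Under monotonicity conditions the equilibrium is unique and there is nothing to select \cite{BLL,CDLL}. Without them, compactness arguments show that limit points are weak equilibria \cite{La}, but do not show that there is a limit. Selection has been proved when the problem reduces to a scalar conservation law \cite{CDFP,DF,GM,Gr}, and for potential games, where the limit minimizes a control problem. The latter results cover finite state games \cite{CD}, linear-quadratic games \cite{CDi} and, very recently, submodular potential games \cite{DJS}. As observed in \cite{DJS}, without a potential it is not clear even what the limit should be. On the hyperbolic side, the vanishing viscosity theorem of Bianchini and Bressan \cite{BB} allows nonconservative systems, but requires one space dimension, strict hyperbolicity and small total variation.

Here we solve both problems in the order-preserving regime, with no potential. Call a map $\xi:\RR^k\to\RR^k$ \emph{quasi-increasing} if $\xi^i$ increases in $x_j$ for $j\ne i$. For \eqref{NTE} we assume that
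\begin{equation}\label{A:f}
\begin{gathered}
f\text{ is uniformly continuous, bounded by }M\text{ and $L$-Lipschitz in }(x,u),\\
\text{quasi-increasing in }x\text{ and increasing in }u,
\end{gathered}
\end{equation}
\begin{equation}\label{A:g}
\begin{gathered}
g\text{ has the same regularity, and is increasing in }x\text{ and quasi-increasing in }u,\\
u_T\text{ is bounded and increasing.}
\end{gathered}
\end{equation}
Up to the change $u\mapsto-u$, these are the sign conditions of Lions and Seeger \cite{LS}. They construct a minimal and a maximal weak solution, show that the two may differ, and prove uniqueness and the convergence of $u^\eps$ when a continuous solution exists. Since solutions are bounded, \eqref{A:f} covers the Burgers system $f=u$ after a truncation.

For \eqref{Nplayer} and \eqref{MFG} we assume that
\begin{equation}\label{A:MFG}
\begin{gathered}
F^i=F^i(x_i,y_i),\ \ P^i=P^i(x,y_i,\mu),\ \ Q^i=Q^i(x,\mu)\text{ are bounded by $M$ and $L$-Lipschitz,}\\
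F\text{ is increasing in }y,\quad P\text{ and }Q\text{ are quasi-increasing in }x\text{ and increasing in }\mu.
\end{gathered}
\end{equation}
Measures carry the stochastic order and the distance $\dd$ of Section \ref{sec:prelim}. A game with Hamiltonian $H(x,p)=\sum_iH_i(x_i,p_i)$ and costs $c(x,\mu)$, $c_T(x,\mu)$ corresponds to
\[
F=-D_pH(x,-y),\qquad P=D_xH(x,-y)-D_xc,\qquad Q=-D_xc_T.
\]
The sign conditions then say that the costs are submodular, as in \cite{DFFN,DJS}; see also \cite{MZ}. The case $H=|p|^2/2$ is again covered by truncation.

\subsection{Summary of main results}

We state the results briefly; the precise versions are Theorems \ref{T:wp}, \ref{T:selection} and \ref{T:MFG}. Set
\begin{equation}\label{fbar}
\bar f(t,x,a,b)=\int_0^1f(t,x,a+\theta(b-a))\,d\theta,\qquad u^\pm(t,x)=\lim_{r\downarrow0}u(t,x\pm r\one).
\end{equation}
The measure $\bar f(t,x,u^-,u^+)\cdot\nabla u$ is the product of Vol'pert \cite{V}, which is one of many possible nonconservative products \cite{DLM}.

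\begin{theorem}
Assume \eqref{A:f} and \eqref{A:g}. Then there is exactly one increasing solution of
\begin{equation}\label{Volpert}
\del_tu+\bar f(t,x,u^-,u^+)\cdot\nabla u+g(t,x,u)=0,\qquad u(T,\cdot)=u_T,
\end{equation}
and it depends monotonically on $(f,g,u_T)$.
\end{theorem}

The noise may be degenerate, for instance one-dimensional in the direction $\one=(1,\dots,1)$. We only assume that
\begin{equation}\label{A:sigma}
\sigma\text{ is bounded and continuous, and, for some }c_0>0,\quad|\sigma(t,x)^Tp|\ge c_0\,p\cdot\one\quad\text{for all }p\ge0.
\end{equation}

\begin{theorem}
For every $\sigma$ satisfying \eqref{A:sigma}, solutions of \eqref{visc} converge in $C([0,T],L^p_\loc)$, $p<\infty$, to the solution $u$ of \eqref{Volpert}. From every point of continuity of $u$, the stochastic characteristics converge to a single solution of \eqref{chars}, which does not depend on $\sigma$.
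\end{theorem}

\begin{theorem}\label{T:intro}
Assume \eqref{A:MFG}, and let $\mu_0$ be any probability measure. For all but countably many $a\in\RR$, the following holds when the initial distribution is the translate of $\mu_0$ by $a\one$. There is one solution of \eqref{MFG} with $\eps=0$ whose flow of laws is the limit, both of the empirical measures in \eqref{Nplayer} as $N\to\infty$, and of the conditional laws in \eqref{MFG} as $\eps\to0$, for every constant $\sigma$ satisfying \eqref{A:sigma}.
\end{theorem}

Exceptional initial conditions are to be expected, because the limit can be random when the population starts on a shock \cite{DF}. In contrast with \cite{DJS}, we obtain no rate of convergence. Like that work, we do not treat closed-loop equilibria.

The main step is the comparison principle of Section \ref{sec:comp}. As long as two solutions are almost ordered, a translation along the diagonal keeps them so; this idea comes from \cite{LS} and is also central in \cite{DJS}. The difficulty is that the order could be lost all at once, when shocks collide. In several dimensions such a collision may involve infinitely many shocks, with unrelated normals and states. We exclude it in Lemma \ref{L:collision} without describing its geometry, by following a path whose speed is determined by a running maximum over its own future.

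In Section \ref{sec:noise} we show that small noise limits are sub and supersolutions. We use half-relaxed limits \cite{BP}, travelling wave barriers as in the theory of front propagation \cite{BS}, and the sliding method \cite{BN}, in a probabilistic form that needs no master equation. For scalar equations, a notion of viscosity solution that prescribes the speed of shocks was introduced by Giga \cite{Gi}.

\subsection{A note on the choice of noise}

It is shown in \cite{LS} that adding a term $\eps\theta(t)|\del_xu^\eps|^2$ to the viscous Burgers equation can produce any intermediate shock speed. This does not conflict with our results. Such a term changes the backward equation, whereas we perturb only the dynamics of the state. The backward variable then remains almost a martingale over short times. Near a shock it is therefore a convex combination of the two adjacent states, which explains the segment in \eqref{fbar}.

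Condition \eqref{A:sigma} cannot be weakened for constant $\sigma$. Suppose $\sigma^Tp=0$ for some nonzero $p\ge0$, and take $m=1$, $f=u\one$, $g=0$, and $u_T$ a function of $p\cdot x$. Then every solution of \eqref{chars} survives the addition of noise.

Selection by small shocks under strategic complementarities is a classical theme in economics. Our sliding argument is a relative of the contagion arguments used for binary action games in \cite{FP,BFP}. For static games with several actions, the selected equilibrium is known to depend on the noise in general \cite{FMP}, in contrast with the results above.

\subsection{Notation}

We write $|\cdot|$ for the maximum norm, and identify a scalar $r$ with the vector $r\one$. Inequalities (including strict ones), maxima, positive parts and semicontinuity are understood coordinate by coordinate. Increasing means nondecreasing. We write $\ip\varphi\mu=\int\varphi\,d\mu$, and $\mu+a$ for the translate of $\mu$ by $a\one$. All filtrations satisfy the usual conditions.

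\section{Preliminary results}\label{sec:prelim}

\subsection{States and trajectories}

In order to treat both problems together, we let $(E,\nu)$ stand for either $(\RR^d,0)$, with $x$ identified with $\delta_x$, or $(\mcl P,1)$. Here $\mcl P$ is the space of probability measures on $\RR^d$ with the weak topology. On $\mcl P$ we set
\[
\dd(\mu,\mu')=\inf\EE[|X-X'|\wedge1],\qquad \dd^+(\mu,\mu')=\inf\EE[|(X-X')_+|\wedge1],
\]
the infima being over couplings. The first is a metric for the weak topology. The second is continuous and satisfies the triangle inequality. We write $\mu\le\mu'$ if $\ip\varphi\mu\le\ip\varphi{\mu'}$ for all increasing $\varphi\in C_b^\infty$. This is a closed partial order, and by Strassen's theorem it is equivalent to $\dd^+(\mu,\mu')=0$.

A \emph{velocity} is a bounded measurable field $\xi(s,y)$ that is uniformly Lipschitz and quasi-increasing in $y$. A \emph{trajectory} with velocity $\xi$ is the curve in $E$ formed by the laws of a solution of $dX_s=\xi(s,X_s)ds+\sqrt{2\nu}\,dB_s$.

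\begin{lemma}\label{L:traj}
\begin{enumerate}[(a)]
\item Trajectories with ordered initial states and ordered velocities are ordered.
\item Trajectories with uniformly bounded velocities that start in a compact set are equicontinuous and remain in a compact set. For a fixed Lipschitz bound, they depend continuously on the initial time, the initial state, and $\xi\in L^1_sL^\infty_y$.
\item Let $\xi\in C_b^\infty$, and let $\varphi_s$ solve $\del_s\varphi+\xi\cdot\nabla\varphi+\nu\Delta\varphi=0$ with an increasing terminal value in $C_b^\infty$. Then $\varphi_s$ is increasing, and $\ip{\varphi_s}{\gamma_s}$ is constant along every trajectory $\gamma$ with velocity $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Kamke's comparison theorem for quasi-increasing ODEs (see \cite[Lemma 3.1]{LS}), applied to $X-\sqrt{2\nu}B$ with an ordered coupling of the initial states. Part (b) follows from Prokhorov's theorem and Gr\"onwall's lemma, and (c) from (a) and the Feynman--Kac formula.
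\end{proof}

Let $f$ satisfy \eqref{A:f}. For bounded measurable $a,b:[0,T]\to\RR^m$, we denote by $\bar f[a,b]$ the velocity $\bar f(s,y,a_s,b_s)$, and we set $f[b]=\bar f[b,b]$. We repeatedly use that, for $\kappa\ge0$,
\begin{equation}\label{fmono}
\bar f[a,b]\le\bar f[a',b']+L\kappa\qquad\text{if }a\le a'+\kappa\text{ and }b\le b'+\kappa.
\end{equation}
We also use Hahn's insertion theorem: if $u\le v$ on a metric space, with $u$ upper and $v$ lower semicontinuous, then there is a continuous $h$ with $u\le h\le v$.

\subsection{Increasing functions of bounded variation}

We recall the following facts from \cite[Sections 3.7 and 3.10]{AFP}. If $u\in L^\infty\cap BV_\loc$, then $|Du|$-a.e.\ point is of one of two kinds. It is either an approximate jump point, with traces $u^l\ne u^r$ and normal $\mathsf n$, or a point where $u$ has an approximate limit $u^l=u^r$. On the jump set, $Du$ is $(u^r-u^l)\otimes\mathsf n$ times the surface measure. For $\Phi\in C^1$, Vol'pert's chain rule reads
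\begin{equation}\label{chain}
D\Phi(u)=\Big(\int_0^1\nabla\Phi(u^l+\theta(u^r-u^l))d\theta\Big)Du.
\end{equation}

\begin{lemma}\label{L:inc}
Let $u\in C([0,T],L^1_\loc)$ be bounded and increasing in $x$. Then $u^+$ is upper and $u^-$ is lower semicontinuous in $(t,x)$, and $u^+(t,\cdot)=u^-(t,\cdot)$ a.e. If moreover $|\del_tu^k|\le M(1+\one\cdot\nabla u^k)$ as measures for every $k$, then
\begin{equation}\label{cone}
u^+(t,x)\le u^-(s,y)+M|s-t|\qquad\text{whenever }y>x+M|s-t|,
\end{equation}
and, for a suitable orientation of $\mathsf n$, $(u^l,u^r)=(u^-,u^+)$ at points of both kinds.
\end{lemma}

\begin{proof}
The function $u^+$ is the infimum over $r>0$ of the averages of $u(t,\cdot)$ on $x+[0,r]^d$, and these are continuous in $(t,x)$. The case of $u^-$ is symmetric. On each line parallel to $\one$, $u^+$ and $u^-$ differ at no more than countably many points.

The bound on $\del_tu$ implies that $u+Mt$ increases along $(1,M\one)$ and that $u-Mt$ increases along $(-1,M\one)$. This gives \eqref{cone}. Together with semicontinuity, \eqref{cone} shows that $u(s,y)\to u^\pm(t,x)$ as $(s,y)\to(t,x)$ in the two opposite open cones $\pm(y-x)>M|s-t|$. This identifies the traces.
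\end{proof}

\section{A comparison principle for discontinuous solutions}\label{sec:comp}

\subsection{Sub and supersolutions}

A \emph{payoff} is a family of maps $\Gamma_t:C([t,T],E)\to\RR^m$. One should think of $\Gamma_t[\gamma]$ as the value of the backward variable at time $t$ when the state is known to follow $\gamma$.

\begin{definition}\label{D:sub}
Let $f$ satisfy \eqref{A:f}, and let $u:[0,T]\times E\to\RR^m$ be bounded, upper semicontinuous and increasing in the state. A trajectory $\gamma$ on $[t,T]$ is an \emph{upper path} for $u$ if its velocity is $f[b]+\eta$, where $\eta>0$, $b$ is continuous, and $u(s,\gamma_s)\le b_s$ on $[t,T]$. We call $u$ a \emph{subsolution} for $(f,\Gamma)$ if the following hold.
\begin{itemize}
\item[(C)] For all $t\in[0,T]$ and every upper path $\gamma$ on $[t,T]$, $u(t,\gamma_t)\le\Gamma_t[\gamma]$.
\item[(J)] For every $\eta>0$ there is $\tau>0$ with the following property. If $a\le b$ are constant vectors, $0<t'-t\le\tau$, and $\gamma$ is a trajectory on $[t,t']$ with velocity at least $\bar f[a,b]+\eta$, then
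\[
u(s,\gamma_s)\le b\text{ on }[t,t']\ \text{ and }\ u(t',\gamma_{t'})\le a\qquad\Longrightarrow\qquad u(t,\gamma_t)\le a+\eta.
\]
\end{itemize}
\emph{Supersolutions} $v$ are bounded, lower semicontinuous, increasing in the state, and defined symmetrically. A \emph{lower path} has velocity $f[b]-\eta$ with $v(s,\gamma_s)\ge b_s$, and (C) reads $v(t,\gamma_t)\ge\Gamma_t[\gamma]$. In (J) the velocity is at most $\bar f[a,b]-\eta$, and the implication is
\[
v(s,\gamma_s)\ge a\text{ on }[t,t']\ \text{ and }\ v(t',\gamma_{t'})\ge b\qquad\Longrightarrow\qquad v(t,\gamma_t)\ge b-\eta.
\]
\end{definition}

Condition (C) expresses the equation away from shocks, and for $t=T$ it is the terminal condition. Condition (J) prescribes the speed of shocks. By Lemma \ref{L:traj}(a), it is enough to check (J) when the velocity equals $\bar f[a,b]\pm\eta$.

\subsection{The comparison theorem}

Fix $f^+$ and $f^-$ satisfying \eqref{A:f}, and $w>0$. A \emph{pair} with control $(a,b)$, where $a$ and $b$ are bounded and measurable, consists of two trajectories $(\gamma,\gamma')$ with respective velocities
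\[
\bar f^+[a,b]+w\qquad\text{and}\qquad\bar f^-[a-w,b-w]-w.
\]
We write $z_s=(s,\gamma_s,\gamma'_s)$. A set $\mcl K\subset[0,T]\times E\times E$ is \emph{invariant} if every pair that starts in $\mcl K$ remains in $\mcl K$.

\begin{theorem}\label{T:comp}
Let $u$ be a subsolution for $(f^+,\Gamma^+)$ and $v$ a supersolution for $(f^-,\Gamma^-)$. Let $\mcl K$ be compact and invariant, and assume that $\Gamma^+_t[\gamma]<\Gamma^-_t[\gamma']+w$ for every $t$ and every pair on $[t,T]$ in $\mcl K$. Then each $(t,\mu,\mu')\in\mcl K$ is the starting point of a pair in which $\gamma$ is an upper path for $u$ and $\gamma'$ is a lower path for $v$. In particular,
\[
u(t,\mu)\le\Gamma^+_t[\gamma]<\Gamma^-_t[\gamma']+w\le v(t,\mu')+w.
\]
\end{theorem}

For $z=(t,\mu,\mu')\in\mcl K$, we write $u(z)=u(t,\mu)$ and $\tilde v(z)=v(t,\mu')+w$. The next lemma is the heart of the paper.

\begin{lemma}\label{L:collision}
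Let $t_0<T$. If $u\le\tilde v$ on $\mcl K\cap\{t>t_0\}$, then $u\le\tilde v$ on $\mcl K\cap\{t=t_0\}$.
\end{lemma}

\begin{proof}
To simplify the notation we take $t_0=0$. Let $z_0\in\mcl K\cap\{t=0\}$ and $c=\tilde v(z_0)$. Suppose that $u(z_0)\not\le c$, and choose $\kappa>0$ such that
\begin{equation}\label{contra}
u(z_0)\not\le c+2\kappa\qquad\text{and}\qquad(2L+1)\kappa\le w.
\end{equation}
Let $R$ bound $|u|$ and $|\tilde v|$, and let $h$ be continuous on $\mcl K\cap\{t>0\}$ with $u\le h\le\tilde v$. Fix an integer $J\ge1+2mR/\kappa$. If $S$ is a continuous decreasing function from an interval to $[-R,R]^m$, the interval can be cut into at most $J$ pieces on each of which $S$ oscillates by at most $\kappa$, as is seen by considering $S\cdot\one$.

Set $\eta=\kappa/(J+1)$. Choose $\tau$ so small that (J) holds for $u$ and $v$ with this $\eta$, and that $\tilde v(z_s)\ge c-\kappa$ on $[0,\tau]$ along every pair issued from $z_0$.

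\emph{Step 1: a path along which $u$ stays large.} Let $s_*\in(0,\tau)$. Given $S\in C([s_*,\tau],[-R,R]^m)$, extended by $R$ on $[0,s_*)$, let $z$ be the pair issued from $z_0$ with control $(c,c\vee S)$. By Lemma \ref{L:traj}(b) and Schauder's theorem, we can choose $S$ so that
\begin{equation}\label{runmax}
S(s)=\max_{s\le r\le\tau}h(z_r)
\end{equation}
for $s\in[s_*,\tau]$. We claim that
\begin{equation}\label{large}
\max_k\,(h^k(z_\tau)-c^k)\ge\kappa.
\end{equation}
Suppose not; then $u(z_\tau)\le c+\kappa$. Cut $[s_*,\tau]$ as above at points $\tau=s_0>\dots>s_{J'}=s_*$, with $J'\le J$, and put $s_{J'+1}=0$. Set
\[
a_j=c+\kappa+j\eta\qquad\text{and}\qquad b_j=a_j\vee S(s_{j+1}).
\]
On $[s_{j+1},s_j]$ we have $u(z_s)\le b_j$ and $a_j\le c+2\kappa$, and, in the interior of this interval, $b_j\le(c\vee S)+2\kappa$. By \eqref{fmono} and \eqref{contra}, the velocity of $\gamma$ there is at least $\bar f^+[a_j,b_j]+\eta$. So, by (J), $u(z_{s_j})\le a_j$ implies $u(z_{s_{j+1}})\le a_{j+1}$. We arrive at $u(z_0)\le c+2\kappa$, which contradicts \eqref{contra} and proves \eqref{large}.

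\emph{Step 2: the limit $s_*\to0$.} The function $h$ is uniformly continuous away from $t=0$, so the functions $S$ are locally equicontinuous on $(0,\tau]$. Along a sequence $s_*\to0$ they converge locally uniformly, and hence in $L^1$. We obtain a pair $z$ issued from $z_0$, with control $(c,c\vee S)$, that satisfies \eqref{large} and satisfies \eqref{runmax} on all of $(0,\tau]$. Since $S$ is decreasing, it extends continuously to $s=0$.

\emph{Step 3: $v$ remembers the running maximum.} Cut $[0,\tau]$ as above at new points $\tau=s_0>\dots>s_{J'}=0$, with $J'\le J$. For $s_{j+1}\le s\le r\le s_j$, we claim that
\begin{equation}\label{carry}
\tilde v(z_r)\ge S(s_j)-\kappa\qquad\Longrightarrow\qquad\tilde v(z_s)\ge\tilde v(z_r)-\eta.
\end{equation}
Indeed, let $a=c-\kappa-w$ and $b=\tilde v(z_r)-w$. Then $a\le b$ and $v\ge a$ along $\gamma'$, and on $[s,r]$ we have $(c\vee S)-w\le b+2\kappa$. The velocity of $\gamma'$ is therefore at most $\bar f^-[a,b]-\eta$, and (J) gives \eqref{carry}.

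We now show by induction that $\tilde v(z_{s_j})\ge S(s_j)-j\eta$. This holds for $j=0$, because $\tilde v\ge h$. If it holds for some $j<J'$, then \eqref{carry}, applied from time $s_j$, gives
\[
\tilde v(z_r)\ge S(s_j)-(j+1)\eta\ge S(s_j)-\kappa\qquad\text{for all }r\in[s_{j+1},s_j].
\]
We may thus apply \eqref{carry} from each such $r>0$, and find $\tilde v(z_{s_{j+1}})\ge h(z_r)-\eta$. In view of \eqref{runmax}, these two bounds yield $\tilde v(z_{s_{j+1}})\ge S(s_{j+1})-(j+1)\eta$.

For $j=J'$ we obtain $c\ge S(0)-J\eta>h(z_\tau)-\kappa$, which contradicts \eqref{large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:comp}]
Suppose first that $u\le\tilde v$ on $\mcl K\cap\{s\ge t\}$, and insert a continuous $h$ between them on this compact set. From any point of $\mcl K$ at time $t$, Schauder's theorem gives a pair with continuous control $(b,b)$ such that $b_s=h(z_s)$ on $[t,T]$. Then $\gamma$ is an upper path and $\gamma'$ is a lower path. By (C), the conclusion of the theorem holds at that point, and in particular $u<\tilde v$ there.

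It remains to show that the compact set $\{z\in\mcl K:\max_k(u^k-\tilde v^k)(z)\ge0\}$ is empty. If it is not, let $t_0$ be the largest time at which it has a point. By (C) at time $T$, we have $t_0<T$. Lemma \ref{L:collision} gives $u\le\tilde v$ on $\mcl K\cap\{s\ge t_0\}$. The first paragraph then gives $u<\tilde v$ at time $t_0$, a contradiction.
\end{proof}

To build invariant sets, let $\delta$ solve $-\dot\delta=L(\delta+w)+3w$ with $\delta(T)=w$. Then $0<\delta\le Cw$, where $C$ depends only on $L$ and $T$. At any $(s,x)$ where $f^+(s,x,\cdot)\le f^-(s,x,\cdot)+w$, we have
\begin{equation}\label{shift}
\bar f^+(s,x,a,b)+w+\dot\delta\le\bar f^-(s,x+\delta,a-w,b-w)-w.
\end{equation}

\begin{corollary}\label{C:comp}
Let $E=\RR^d$, let $u$ be a subsolution for $(f^+,\Gamma^+)$, and let $v$ be a supersolution for $(f^-,\Gamma^-)$. Assume that $f^+\le f^-$, and that $\Gamma^+_t[X]\le\Gamma^-_t[Y]$ whenever $X<Y$ on $[t,T]$. Then, for all $t$ and $x<y$, there are an upper path $X$ for $u$ from $(t,x)$ and a lower path $Y$ for $v$ from $(t,y)$ such that
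\[
u(t,x)\le\Gamma^+_t[X]\le\Gamma^-_t[Y]\le v(t,y).
\]
\end{corollary}

\begin{proof}
By \eqref{shift} and Kamke's theorem, the compact set
\[
\{(s,x',y'):y'\ge x'+\delta(s),\ |x'|\vee|y'|\le R+(M+w)s\}
\]
is invariant. It contains $(t,x,y)$ if $w$ is small and $R$ is large.
\end{proof}

\section{Small noise limits}\label{sec:noise}

\subsection{The half-relaxed limits}

Let $f$ satisfy \eqref{A:f}, let $\Gamma$ be a payoff bounded by $M$, and let $0<\eps_n\to0$. For each $n$ we are given a filtered probability space and, on an interval $[t_n,T]$, three objects: a continuous adapted $E$-valued process $\mu^n$, an $\RR^m$-valued process $U^n$, and a random vector field $\beta^n_s(y)$. The last two are progressively measurable and bounded by $M$. We often omit the index $n$.

We also fix a smooth $\varrho\ge0$ on $\RR^d$, with bounded derivatives and tending to infinity at infinity, such that $\ip\varrho{\mu_s}<\infty$. For $\gamma\in C([t,t'],E)$, set
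\[
\mcl D(\gamma)=\{(s,\mu):t\le s\le t',\ \mu\le\gamma_s\}.
\]
We make four assumptions.

\begin{itemize}
\item[(H1)] For $\varphi\in C_b^\infty([0,T]\times\RR^d)$, and for $\varphi=\varrho$,
\[
d\ip{\varphi_s}{\mu_s}=\big(\ip{\del_s\varphi+\nu\Delta\varphi+\beta_s\cdot\nabla\varphi}{\mu_s}+e^\varphi_s\big)ds+dM^\varphi_s.
\]
As $n\to\infty$, $e^\varphi_s\to0$ uniformly on $\{\mu_s\in\mcl C\}$, for every compact $\mcl C\subset E$. The $M^\varphi$ are continuous martingales with $d[M^\varphi,M^\psi]_s=2\eps_nA_{s,\mu_s}(\nabla\varphi,\nabla\psi)ds$, where either
\[
A_{s,\mu}(p,q)=\ip{\sigma^Tp}\mu\cdot\ip{\sigma^Tq}\mu\qquad\text{or}\qquad A_{s,\mu}(p,q)=\ip{p\cdot q}\mu.
\]
In the first case, $\sigma$ satisfies \eqref{A:sigma}, and is constant if $E=\mcl P$.
\item[(H2)] $\beta_s\le f(s,\cdot,U_s)$.
\item[(H3)] There is a modulus $\omega$, independent of $n$, such that $|U_s-\EE[U_t|\mcl F_s]|\le\omega(t-s)$ for $s\le t$.
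\item[(H4)] Given $t$, $\gamma\in C([t,T],E)$ and $\eta>0$, there are $r>0$ and an open set $\mcl O\supset\mcl D(\gamma)$ in $[0,T]\times E$ such that, for large $n$ and $|s-t|<r$,
\[
U_s\le\Gamma_t[\gamma]+\eta\quad\text{a.s. on}\quad\big\{\PP\big((s',\mu_{s'})\in\mcl O\text{ for all }s'\ge s\,\big|\,\mcl F_s\big)\ge1-r\big\}.
\]
\end{itemize}

In both cases of (H1), $\|p\|_A:=A_{s,\mu}(p,p)^{1/2}$ is a seminorm, and, for some $c_0>0$, $\|p\|_A\ge c_0\ip{p\cdot\one}\mu$ whenever $p\ge0$.

To localize, we fix $R>0$ and set
\[
K_1=\sup(|\Delta\varrho|+dM|\nabla\varrho|),\qquad K_2=2Mc_0^{-1}\sup_{s,\mu}\|\nabla\varrho\|_A,\qquad\rho_s=\ip\varrho{\mu_s}-R-(K_1+K_2)s.
\]
In this section $z_s$ denotes $(s,\mu_s,\rho_s)$. Whenever $\rho_s\le1$, it belongs to the compact set
\[
\mcl Z=\{(s,\mu,\rho)\in[0,T]\times E\times(-\infty,1]:\ip\varrho\mu\le\rho+R+(K_1+K_2)s\}.
\]
Consider all sequences whose $n$th term lies, for some $s$, in the support of the law of $(z^n_s,U^n_s)$. Let $\mcl L$ be the compact set of their limit points in $\mcl Z\times\RR^m$. With the convention $\sup\emptyset=-M$, define
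\[
\bar u(t,\mu)=\sup\{c:(t,\mu',\rho,c)\in\mcl L,\ \mu'\le\mu,\ \rho\le0\}.
\]
This function is bounded, upper semicontinuous and increasing in $\mu$. It takes into account all events of positive probability, however unlikely.

\begin{theorem}\label{T:noise}
Assume (H1)--(H4).
\begin{enumerate}[(a)]
\item The function $\bar u$ is a subsolution for $(f,\Gamma)$.
\item Let $\gamma$ be an upper path for $\bar u$ on $[t,T]$. Assume that $t_n\to t$, that $\mu^n_{t_n}\to\gamma_t$ in probability, and that $\PP(\ip\varrho{\mu^n_{t_n}}\le R)\to1$. Then, for every open $\mcl O\supset\mcl D(\gamma)$, the probability that $(s,\mu^n_s)\in\mcl O$ for all $s$ tends to one.
\end{enumerate}
\end{theorem}

The reflection $(y,u)\mapsto(-y,-u)$ gives a mirror statement. If the inequalities in (H2), in the bound on $U_s$ in (H4), and in $\mcl D(\gamma)$ are reversed, then the corresponding lower limit $\underline u$ is a supersolution, and $\mu^n$ stays asymptotically above its lower paths.

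\subsection{A Lyapunov function}

A function of $z=(s,\mu,\rho)$ is \emph{cylindrical} if it is a smooth function of $s$, $\rho$, and finitely many quantities $\ip{\varphi^j_s}\mu$ with $\varphi^j\in C^\infty_b$. Below, $o(1)$ denotes a quantity bounded by a deterministic sequence that tends to zero as $n\to\infty$.

\begin{lemma}\label{L:Lyap}
Let $\gamma$ be a trajectory on $[t,t']$ with velocity $\xi\in C_b^\infty$, and let $\mcl N$ be an open neighborhood in $\mcl Z$ of
\[
\mcl Z_\gamma=\{(s,\mu,\rho)\in\mcl Z:(s,\mu)\in\mcl D(\gamma),\ \rho\le0\}.
\]
There are $r>0$ and a cylindrical function $\phi\ge0$ with the following properties.
\begin{enumerate}[(a)]
\item If $\mu\le\gamma_t$ and $\rho\le0$, then $\phi(t,\mu,\rho)\le1$.
\item If $s\in[t-r,t']$ and $\phi(z_s)\le4$, then $z_s\in\mcl N$.
\item While $\phi(z_s)\le4$, the process $\phi(z_s)$ has drift at most
\[
\ip{p\cdot(\beta_s-\xi)}{\mu_s}-K_2\pi-\frac1T+o(1),
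\]
and quadratic variation $2\eps_n\alpha\,ds$, where $\alpha=\|p+\pi\nabla\varrho\|_A^2$. Here $p=p(z)\in C_b(\RR^d,\RR^d)$ and $\pi=\pi(z)\in\RR$ are nonnegative and depend continuously on $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, there is $r_0\in(0,1)$ such that the compact set $\mcl B=(\mcl Z\setminus\mcl N)\cap\{\rho\le r_0\}$ has no point with $(s,\mu)\in\mcl D(\gamma)$.

Let $(\hat s,\hat\mu,\hat\rho)\in\mcl B$ with $\hat s\in[t,t']$. Since $\hat\mu\not\le\gamma_{\hat s}$, there is an increasing $\varphi\in C^\infty_b$ with $\ip\varphi{\hat\mu-\gamma_{\hat s}}>1$. Solve the equation of Lemma \ref{L:traj}(c) backward, starting from $\varphi$ at a time $s_1>\hat s$, after extending $\xi$ beyond $T$ if needed. Set
\[
\ell(s,\mu)=\ip{\varphi_s}\mu-\ip{\varphi_t}{\gamma_t}.
\]
If $s_1$ is close to $\hat s$, then $\ell(\hat s,\hat\mu)>1$. Let $\zeta(s)$ be a smooth decreasing function that equals $1$ near $\hat s$, and $0$ near and after $s_1$.

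Finitely many of the open sets $\operatorname{int}\{\zeta_j=1\}\cap\{\ell_j>1\}$ obtained in this way cover $\mcl B\cap\{t\le s\le t'\}$. They therefore cover $\mcl B\cap\{t-r\le s\le t'\}$ for some $r>0$. Let $\chi$ be smooth and increasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=5$ on $[1,\infty)$, and define
\[
\phi=\sum_j\zeta_j\,\chi(\ell_j)+\chi(\rho/r_0)+\frac{T-s}T.
\]
Properties (a) and (b) hold by construction. By (H1), $\ell_j(s,\mu_s)$ has drift $\ip{\nabla\varphi^j_s\cdot(\beta_s-\xi)}{\mu_s}+o(1)$, and $\rho_s$ has drift at most $-K_2+o(1)$. Since $\zeta_j'\le0$, It\^o's formula gives (c), with $p=\sum_j\zeta_j\chi'(\ell_j)\nabla\varphi^j_s$ and $\pi=\chi'(\rho/r_0)/r_0$.
\end{proof}

\subsection{Identification of the shock speed}

\begin{proof}[Proof of Theorem \ref{T:noise}]
We use two consequences of the definition of $\bar u$. First, suppose that $\bar u(s,\gamma_s)\le b_s$ on $[t,t']$, with $b$ continuous on $[0,T]$, and let $\kappa>0$. By compactness, $\mcl Z_\gamma$ has a neighborhood $\mcl N$ such that, for large $n$ and every $s$,
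\begin{equation}\label{apriori}
U_s\le b_s+\kappa\quad\text{a.s. on }\{z_s\in\mcl N\}.
\end{equation}
Second, let $\phi$ be as in Lemma \ref{L:Lyap}. If $U_s\le c$ a.s.\ on $\{\phi(z_s)<3/2\}$ for all large $n$ and all $s$ near $t$, and if $c\ge-M$, then $\bar u(t,\gamma_t)\le c$.

\emph{Step 1: condition (C) and part (b).} Let $\gamma$ be an upper path, with velocity $f[b]+\eta$, and let $\mcl O\supset\mcl D(\gamma)$ be open. Mollification gives a velocity $\xi\in C_b^\infty$ with $f[b]+\eta/2\le\xi\le f[b]+\eta$. Its trajectory from $\gamma_t$ lies below $\gamma$. We apply Lemma \ref{L:Lyap} to this trajectory, with $\mcl N\subset\mcl O\times\RR$ so small that \eqref{apriori} holds with $L\kappa\le\eta/2$.

By (H2), $\beta_s\le\xi$ while $\phi\le4$, so $\phi(z_s)$ has negative drift there for large $n$. By Doob's inequality, on the event $\{\phi(z_s)\le2\}$, the conditional probability that $\phi$ later reaches $4$ is $O(\eps_n)$. This proves (b) and, together with (H4), condition (C).

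\emph{Step 2: reduction of (J) to a scalar problem.} Given $\eta$, choose $\kappa$ and $\tau$ with $(6L+4)\kappa\le\eta$ and $\omega(2\tau)\le\kappa$. Let $a$, $b$, $t$, $t'$ and $\gamma$ satisfy the hypotheses in (J). As in Step 1, we may replace the velocity of $\gamma$ by $\xi\in C_b^\infty$ with $\xi\ge\bar f[a,b]+\eta/2$. Choose $\mcl N$ so that \eqref{apriori} holds and, by the same argument, $U_{t'}\le a+\kappa$ on $\{z_{t'}\in\mcl N\}$. Let $\phi$ and $r\le\tau$ be given by Lemma \ref{L:Lyap}. From now on $s\in[(t-r)\vee t_n,t']$.

Let $\hat U_s$ be a right-continuous version of $\EE[U_{t'}|\mcl F_s]$, and define the bounded submartingale
\[
\theta_s=\max_k\frac{(\hat U^k_s-a^k-\kappa)_+}{b^k-a^k+\kappa}.
\]
By (H3) and \eqref{apriori}, wherever $\phi<4$ we have
\begin{equation}\label{theta}
\theta_s\le1,\qquad\theta_{t'}=0,\qquad U_s\le a+\theta_s(b-a)+3\kappa.
\end{equation}
By right-continuity, the first inequality holds a.s.\ at all such times simultaneously. In view of (H2), the drift of $\phi(z_s)$ on $\{\phi<4\}$ is at most $H(z_s,\theta_s)-1/T+o(1)$, where
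\[
H(z,\theta)=\ip{p\cdot\big(f[a+\theta(b-a)]-\bar f[a,b]\big)}\mu-K_2\pi.
\]
The function $H$ is continuous on $\mcl Z\times[0,1]$, and is Lipschitz and increasing in $\theta$. By the definition of $\bar f$, $\int_0^1H\,d\theta\le0$. The choice of $K_2$ gives
\[
H\le2Mc_0^{-1}\|p\|_A-K_2\pi\le2Mc_0^{-1}\sqrt\alpha.
\]
Hence there is $\alpha_0>0$ such that $H\le1/(2T)$ wherever $\alpha\le\alpha_0$. The function
\[
q=\frac{1/(2T)-H}{\alpha\vee\alpha_0}
\]
is then continuous and decreasing in $\theta$, and, for some $c_1>0$,
\begin{equation}\label{q}
\alpha q\le\frac1{2T}-H\qquad\text{and}\qquad\int_0^1q\,d\theta\ge3c_1\qquad\text{on }\mcl Z.
\end{equation}

\emph{Step 3: the wave profile.} Since $q$ decreases in $\theta$, we have $\int_0^\theta q\ge3c_1\theta$, and $q\ge2c_1$ on $\mcl Z\times[0,\theta_1]$ for some $\theta_1>0$. By the Stone--Weierstrass theorem there is $\tilde q$, cylindrical in $z$ and smooth in $\theta$, with $q-c_1\le\tilde q\le q$. Let $\chi_0(\theta)\in[0,1]$ be a smooth cutoff that equals $1$ on $[0,\theta_0]$ and $0$ on $[2\theta_0,1]$, and set
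\[
G(z,\theta)=\int_0^\theta\big(c_1\chi_0+(1-\chi_0)\tilde q\big).
\]
If $\theta_0\le\theta_1/2$ is small enough, then $\del_\theta G\le q$ and $G\ge c_1\theta$, with $G=c_1\theta$ for $\theta\le\theta_0$.

Let $\Theta(z,\cdot)$ solve $\del_\varsigma\Theta=G(z,\Theta)$ with $\Theta(z,0)=\theta_0$ until it reaches $1$, and let it equal $1$ afterwards. Then $\Theta=\theta_0e^{c_1\varsigma}$ for $\varsigma\le0$, and $\Theta=1$ for $\varsigma\ge c_1^{-1}\log(1/\theta_0)$. For $\lambda\in[-1,2]$, define the continuous process
\[
\psi^\lambda_s=\Theta\Big(z_s,\frac{\phi(z_s)-\lambda}{\eps_n}\Big),
\]
with $\psi^\lambda_s=1$ when $z_s\notin\mcl Z$. For large $n$, $\psi^{-1}\equiv1$, and $\psi^\lambda_s<1$ implies $\phi(z_s)<3$.

Every derivative of $\Theta$ that involves $z$ vanishes for $\varsigma\le0$, and is therefore $O(G)$ on $\{\Theta<1\}$. By It\^o's formula and \eqref{q}, the drift of $\psi^\lambda$ on $\{\psi^\lambda<1\}$ is at most
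\begin{equation}\label{psidrift}
\frac G{\eps_n}\Big(H(z_s,\theta_s)-\frac1T+\alpha\,\del_\theta G+o(1)\Big)\le\frac G{\eps_n}\Big(H(z_s,\theta_s)-H(z_s,\psi^\lambda_s)-\frac1{2T}+o(1)\Big).
\end{equation}
Here $G$ and $\del_\theta G$ are evaluated at $(z_s,\psi^\lambda_s)$, and $o(1)$ is uniform in $\lambda$.

\emph{Step 4: sliding.} Fix $n$ large. We claim that, for every $\lambda\in[-1,2]$, almost surely,
\begin{equation}\label{slide}
\theta_s\le\psi^\lambda_s\quad\text{at all times when }\phi(z_s)<4.
\end{equation}
For $\lambda=-1$ this is contained in \eqref{theta}. Suppose that it holds for $\lambda'$, and let $\lambda'\le\lambda\le\lambda'+\eps_n^2$. Then $\theta_s\le\psi^\lambda_s+C\eps_n$ on $\{\phi<4\}$, so \eqref{psidrift} is negative.

Fix $s$, and let $s^*$ be the first time after $s$ at which $\psi^\lambda=1$, or $t'$ if there is none. On the event $\{\psi^\lambda_s<1\}$ we have $\phi(z_{s^*})\le3$, and so $\theta_{s^*}\le\psi^\lambda_{s^*}$ by \eqref{theta}. On that event, optional stopping gives
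\[
\theta_s\le\EE[\theta_{s^*}|\mcl F_s]\le\EE[\psi^\lambda_{s^*}|\mcl F_s]\le\psi^\lambda_s.
\]
Together with \eqref{theta} and right-continuity, this proves \eqref{slide} for $\lambda$. We reach $\lambda=2$ in finitely many steps.

It follows that $\theta_s\le e^{-c_1/(2\eps_n)}$ on $\{\phi<3/2\}$. By \eqref{theta}, $U_s\le a+4\kappa\le a+\eta$ there for large $n$, and we conclude that $\bar u(t,\gamma_t)\le a+\eta$.
\end{proof}

\section{Nonlinear transport systems}\label{sec:NTE}

In this section $E=\RR^d$, and \eqref{A:f} and \eqref{A:g} hold. We consider terminal values $u_T^\eps$ that are increasing, uniformly bounded, and converge a.e.\ to $u_T$. The stochastic version of \eqref{chars} is
\begin{equation}\label{FBSDE}
dX_s=f(s,X_s,U_s)ds+\sqrt{2\eps}\,\sigma(s,X_s)dW_s,\qquad U_s=\EE\Big[u^\eps_T(X_T)+\int_s^Tg(r,X_r,U_r)dr\,\Big|\,\mcl F_s\Big].
\end{equation}
The filtration may be any for which $W$ is a Brownian motion. We enlarge $M$ so that it bounds $|u_T^\eps|+T|g|$.

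For a continuous path $X$, let $s\mapsto\Gamma^\pm_s[X]$ be the solution of $-\dot U_s=g(s,X_s,U_s)$ with $U_T=u_T^\pm(X_T)$.

\begin{lemma}\label{L:payoff}
If $X<Y$, then $\Gamma^+[X]\le\Gamma^-[Y]$. This remains true if $\Gamma^-$ is built from larger data $g$ and $u_T$. Moreover, if $\sigma$ satisfies \eqref{A:sigma}, then any solutions of \eqref{FBSDE} with $\eps=\eps_n\to0$ satisfy (H1)--(H4) for $(f,\Gamma^+)$, and the mirror conditions for $(f,\Gamma^-)$.
\end{lemma}

\begin{proof}
Suppose that $U_s+\int^sg(r,X_r,U_r)dr$ is a bounded submartingale, and that $\bar X$ and $\bar U$ are deterministic, with $-\dot{\bar U}_s\ge g(s,\bar X_s,\bar U_s)$. The function $\hat g=g+Lu$ is increasing in $(x,u)$, and $D=U-\bar U$ satisfies
\[
D_s\le\EE\Big[e^{-L(T-s)}D_T+\int_s^Te^{-L(r-s)}\big(\hat g(r,X_r,U_r)-\hat g(r,\bar X_r,\bar U_r)\big)dr\,\Big|\,\mcl F_s\Big].
\]
Gr\"onwall's lemma gives
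\begin{equation}\label{backward}
|(D_s)_+|\le C\,\EE\Big[|(D_T)_+|+\sup_{r\ge s}|(X_r-\bar X_r)_+|\wedge1\,\Big|\,\mcl F_s\Big].
\end{equation}
The first two claims follow, because $u_T^+(x)\le u_T^-(y)$ for $x<y$. So does (H4), with $\mcl O=\{(s,x):x<\bar X_{s\vee t}+r\}$, because $\limsup_{\eps\to0}u_T^\eps(x+r)\le u_T(x+2r)$. Conditions (H1)--(H3) are immediate.
\end{proof}

\subsection{Existence and uniqueness of Vol'pert solutions}

\begin{definition}
A \emph{Vol'pert solution} of \eqref{NTE} is a bounded function $u\in C([0,T],L^1_\loc)$ that is increasing in $x$, satisfies $u(T,\cdot)=u_T$ a.e., and solves the equation in \eqref{Volpert} in the sense of distributions.
\end{definition}

The product in \eqref{Volpert} is that of a bounded Borel function and the nonnegative measure $\nabla u$. All conclusions of Lemma \ref{L:inc} apply to Vol'pert solutions. No entropy condition is imposed beyond monotonicity.

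\begin{theorem}\label{T:wp}
There is a Vol'pert solution $u$ of \eqref{NTE}, and $u^+$ and $u^-$ are unique. If $\tilde u$ is the solution for data $(\tilde f,\tilde g,\tilde u_T)\ge(f,g,u_T)$ satisfying \eqref{A:f} and \eqref{A:g}, then $u^\pm\le\tilde u^\pm$.
\end{theorem}

\begin{proposition}\label{P:Volpert}
If $u$ is a Vol'pert solution, then $u^+$ is a subsolution for $(f,\Gamma^+)$ and $u^-$ is a supersolution for $(f,\Gamma^-)$.
\end{proposition}

\begin{proof}
By symmetry we treat only $u^+$. Write $\hat f=\bar f(\cdot,\cdot,u^-,u^+)$.

Let $X$ be an upper path on $[t,T]$. By upper semicontinuity, there is $r>0$ such that $\hat f(s,X_s+y)\le\dot X_s$ for $|y|<r$. Since $\nabla u\ge0$, the function $U(s,y)=u(s,X_s+y)$ satisfies $\del_sU+g(s,X_s+y,U)\ge0$ for $|y|<r$. The computation leading to \eqref{backward}, integrated in $y$, gives $u(t,X_t+y)\le\Gamma^+_t[X+r]$ for a.e.\ such $y$. Letting $r\to0$ proves (C).

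For (J), choose $\kappa$ with $(4L+3)\kappa\le\eta$, and let $\tau=\kappa/M$. Let $X$ satisfy the hypotheses in (J), with velocity $\bar f[a,b]+\eta$. There is $r\le\kappa$ such that $u^+\le b+\kappa$ in the tube $\{t\le s\le t',\ |x-X_s|<r\}$, and $u^+\le a+\kappa$ on its face $s=t'$.

Let $\Phi\in C^1(\RR^m,[0,1])$ be increasing, with $\Phi=0$ on $\{c\le a+\kappa\}$ and $\Phi=1$ outside $\{c<a+2\kappa\}$. Set $Z=\Phi(u-M(t'-s))$. By \eqref{chain},
\[
\nabla Z\ge0\qquad\text{and}\qquad\del_sZ+\hat f\cdot\nabla Z\ge0.
\]
The same formula shows that $\nabla Z$ is carried by $\{u^-\le a+3\kappa\}$, since elsewhere $\nabla\Phi$ vanishes on the whole segment in \eqref{chain}. On that set, within the tube,
\[
\hat f\le\bar f(s,X_s,a,b)+4L\kappa\le\dot X_s.
\]
Hence $Z(t,X_t+y)\le Z(t',X_{t'}+y)=0$ for a.e.\ $|y|<r$, and so $u^+(t,X_t)\le a+3\kappa\le a+\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:wp}]
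Proposition \ref{P:Volpert}, Lemma \ref{L:payoff} and Corollary \ref{C:comp} give $u^+(t,x)\le\tilde u^-(t,y)$ for $x<y$. This proves the comparison and uniqueness statements. We turn to existence.

\emph{Step 1: construction.} Let $u^\eps$ be the bounded classical solution of the semilinear system \eqref{visc} with $\sigma=\mathrm{Id}$ and a mollified terminal value. Its gradient is bounded for each $\eps$.

As in \cite[Proposition 5.1]{LS}, $u^\eps$ is increasing in $x$. Indeed, mollify $f$ and $g$ at fixed $\eps$. Each $S=\del_iu^{\eps,k}$ then satisfies
\[
\del_tS+f\cdot\nabla S+\eps\Delta S+cS\le C\|(\nabla u^\eps(t,\cdot))_-\|_\infty
\]
with $c$ bounded, and the maximum principle and Gr\"onwall's lemma give $S\ge0$.

By It\^o's formula, $u^\eps$ yields a solution of \eqref{FBSDE} with $U_s=u^\eps(s,X_s)$. We start it at time $0$ from a law with full support, so that every $X_s$ has full support. On $\{\varrho<R\}$, the functions $\bar u$ and $\underline u$ of Section \ref{sec:noise} then coincide with the usual upper and lower half-relaxed limits of $u^{\eps_n}$.

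Since $R$ is arbitrary, Theorem \ref{T:noise} and Corollary \ref{C:comp} show that the upper limit at $(t,x)$ is at most the lower limit at $(t,y)$ whenever $x<y$. The two limits are therefore $u^+$ and $u^-$ for a single increasing function $u$. For every $t$ they agree at a.e.\ $x$. It follows that $u\in C([0,T],L^1_\loc)$ and that $u^{\eps_n}\to u$ a.e. Also, $u(T,\cdot)=u_T$ a.e., and $u^\pm$ satisfy (J) locally.

\emph{Step 2: the equation away from jumps.} Let $\xi$ be bounded and continuous, with $\xi>f(\cdot,\cdot,u^+)$. On any compact set and for large $n$,
\[
\del_tu^{\eps_n}+\xi\cdot\nabla u^{\eps_n}+g(t,x,u^{\eps_n})+\eps_n\Delta u^{\eps_n}\ge0.
\]
We send $n\to\infty$, and then let $\xi$ decrease to the upper semicontinuous function $f(\cdot,\cdot,u^+)$. With the symmetric argument, this gives
\[
-f(t,x,u^+)\cdot\nabla u\le\del_tu+g(t,x,u)\le-f(t,x,u^-)\cdot\nabla u.
\]
Thus Lemma \ref{L:inc} applies, and \eqref{Volpert} holds as an identity of measures on $\{u^+=u^-\}$.

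\emph{Step 3: the jump condition.} Let $(t,x)$ be an approximate jump point, with traces $u^\pm$ and normal $(\mathsf n_t,\mathsf n_x)$ pointing to the side of $u^+$. It remains to show that $\mathsf n_t+\bar f(t,x,u^-,u^+)\cdot\mathsf n_x=0$.

Suppose that this quantity is negative. Let $a=u^-(t,x)+\eta$ and $b=u^+(t,x)+\eta$, and let $X$ start from $(t,x)$ with velocity $\bar f[a,b]+\eta$. For small $\eta$, $X$ enters the half-space on the side of $u^-$ transversally. By \eqref{cone}, $u^+(s,X_s)\le u+O(s-t)$ on a ball in that half-space whose radius and distance to $(t,x)$ are both of order $s-t$. Hence $u^+(s,X_s)\le a$ for all $s>t$ close to $t$. Since $u^+\le b$ near $(t,x)$, (J) gives $u^+(t,x)\le u^-(t,x)+2\eta$, which is false for small $\eta$. The opposite sign is excluded in the same way, using $u^-$.
\end{proof}

\subsection{Stochastic selection}

\begin{theorem}\label{T:selection}
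Assume \eqref{A:sigma}, and let $u$ be the Vol'pert solution.
\begin{enumerate}[(a)]
\item Let $\eps_n\to0$ and $(t_n,x_n)\to(t,x)$, where $u^+(t,x)=u^-(t,x)$. Let $(X^n,U^n)$ be any solutions of \eqref{FBSDE} with $\eps=\eps_n$ and $X^n_{t_n}=x_n$. Then $U^n_{t_n}\to u(t,x)$ in $L^\infty$.
\item If also $t<T$, there is a solution $(X,U)$ of \eqref{chars}, depending only on $u$ and $(t,x)$, such that, in probability, $X^n\to X$ uniformly and $U^n_s\to U_s$ for each $s>t$. Moreover, $u^-(s,X_s)=U_s=u^+(s,X_s)$ on $[t,T]$.
\item Any bounded classical solutions of \eqref{visc} with terminal values $u^\eps_T$ converge to $u$ in $C([0,T],L^p_\loc)$, for all $p<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Define $\bar u$ and $\underline u$ from the given sequence, with $R>\varrho(x)$. Applying Corollary \ref{C:comp} to $(\bar u,u^-)$ and to $(u^+,\underline u)$, we get $\bar u\le u^+$ and $\underline u\ge u^-$. This proves (a). In the setting of (c), the forward equation in \eqref{FBSDE} with $U_s=u^\eps(s,X_s)$ has bounded continuous coefficients. It therefore has a weak solution, which solves \eqref{FBSDE} by It\^o's formula. So (c) follows from (a) and dominated convergence.

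For (b), fix $r>0$. Corollary \ref{C:comp}, applied twice to $(u^+,u^-)$, gives an upper path $\overline X$ for $u^+$ and a lower path $\underline X$ for $u^-$, both issued from $(t,x)$, such that
\[
\Gamma^+_t[\overline X]\le u^-(t,x+r)\qquad\text{and}\qquad\Gamma^-_t[\underline X]\ge u^+(t,x-r).
\]
They are also an upper path for $\bar u$ and a lower path for $\underline u$. By Theorem \ref{T:noise}(b) and \eqref{backward}, up to errors that vanish in probability,
\[
\underline X\le X^n\le\overline X\qquad\text{and}\qquad\Gamma^-_s[\underline X]\le U^n_s\le\Gamma^+_s[\overline X].
\]
In particular $\underline X\le\overline X$. The difference $D_s=\Gamma^+_s[\overline X]-\Gamma^-_s[\underline X]$ is thus nonnegative, and satisfies $\dot D\le LD$ by \eqref{A:g}. Hence
\[
D_s\le e^{LT}\big(u^-(t,x+r)-u^+(t,x-r)\big)\to0\qquad\text{as }r\to0.
\]
The two bounds on $U^n_s$ therefore converge uniformly to one function $U$, which does not depend on the sequence, and $U^n_s\to U_s$. By Gr\"onwall's lemma, $X^n$ converges to the solution of $\dot X=f(s,X,U)$ with $X_t=x$.

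Since $\underline X\le X\le\overline X$, condition (C) gives $\Gamma^-_s[\underline X]\le u^-(s,X_s)\le u^+(s,X_s)\le\Gamma^+_s[\overline X]$. This proves the last claim in (b). It also shows that $u_T$ is continuous at $X_T$, so we may pass to the limit in the backward equation.
\end{proof}

\begin{example}
Let $d=m=2$, $f=u$, $g=0$, and $u_T=(k_1\one_{\{x_2>0\}},k_2\one_{\{x_1>0\}})$ with $k_1,k_2>0$. This terminal value is not a gradient. Set $y_i=x_i/(k_i(T-t))$. When $y\in(-1,0)^2$, both $U=0$ and $U=(k_1,k_2)$ solve \eqref{chars}. Checking the jump conditions shows that the Vol'pert solution is
\[
u=\begin{cases}
(k_1,k_2)&\text{if }\min(y_1,y_2,y_1+y_2)>-1,\\
(k_1,0)&\text{if }y_1<-1,\ y_2>0,\\
(0,k_2)&\text{if }y_1>0,\ y_2<-1,\\
0&\text{a.e. elsewhere.}
\end{cases}
\]
In the square of nonuniqueness, every admissible noise therefore selects $(k_1,k_2)$ when $(1+y_1)(1+y_2)>y_1y_2$, and $0$ when the inequality is reversed. This is the risk dominance criterion of Harsanyi and Selten \cite{HS}.
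\end{example}

\section{Mean field games with a continuum state space}\label{sec:MFG}

We now take $E=\mcl P$ and assume \eqref{A:MFG}. We first make the two systems precise.

In \eqref{Nplayer}, $(B^1,\dots,B^N)$ is an $\mcl F_t$-Brownian motion, the initial positions are $\mcl F_0$-measurable, and $\mu^N$ denotes the empirical measure of all players. This nondegenerate system has a solution \cite{De}. Every open-loop Nash equilibrium solves it, by the first-order optimality condition.

In \eqref{MFG}, $\sigma$ is constant and $W$ is a Brownian motion on a filtered space $(\Omega,\mcl F_t,\PP)$, whose filtration may be larger than that of $W$. The initial position $X_0$ and the Brownian motion $B$ are independent and are carried by a second space. We let $\mcl G_t$ be the product filtration, and $\mu_t(\omega)$ the law of $X_t(\omega,\cdot)$.

An \emph{approximating sequence for $\mu_0$} is a sequence of random flows $\mu^n$, with $\mu^n_0\to\mu_0$ in probability, of one of two kinds:
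\begin{itemize}
\item the empirical measures of solutions of \eqref{Nplayer}, with $N=N_n\to\infty$;
\item the conditional laws of solutions of \eqref{MFG}, with $0<\eps_n\to0$ and some $\sigma$ satisfying \eqref{A:sigma}.
\end{itemize}
Since $F$ is bounded, such sequences are tight in $C([0,T],\mcl P)$. Let $\mcl S(\mu_0)\neq\emptyset$ be the union of the supports of all limit laws of all approximating sequences for $\mu_0$.

\begin{theorem}\label{T:MFG}
Assume \eqref{A:MFG}, and let $\mu_0\in\mcl P$.
\begin{enumerate}[(a)]
\item If $a>0$, $\zeta\in\mcl S(\mu_0)$ and $\zeta'\in\mcl S(\mu_0+a)$, then $\zeta_t\le\zeta'_t$ for all $t$.
\item For all but countably many $a\in\RR$, the set $\mcl S(\mu_0+a)$ has a single element $\zeta^a$. It is the flow of laws of a solution of \eqref{MFG} with $\eps=0$, and every approximating sequence for $\mu_0+a$ converges to it in probability in $C([0,T],\mcl P)$.
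\end{enumerate}
\end{theorem}

\subsection{The feedback of a single player}

An \emph{environment} on $(\Omega,\mcl F_t,\PP)$ is a triple $(P,Q,Z)$. Here $P_t(x,y)$ is a continuous adapted random field, $Q(x)$ is an $\mcl F_T$-measurable one, both satisfy \eqref{A:MFG} for each $(t,\omega)$, and $Z$ is a continuous square-integrable martingale.

Let $V_t(x)$ be a progressively measurable field that is uniformly Lipschitz in $x$. For a continuous path $\mathsf b$, define
\begin{equation}\label{Phi}
\begin{gathered}
\hat X_s=x+\int_t^sF(\hat X_r,V_r(\hat X_r))dr+\sqrt2(\mathsf b_s-\mathsf b_t)+Z_s-Z_t,\\
\Phi_t(x,\mathsf b)=Q(\hat X_T)+\int_t^TP_s(\hat X_s,V_s(\hat X_s))ds.
\end{gathered}
\end{equation}
Let $\bar\Phi_t(x)$ be the average of $\Phi_t(x,\cdot)$ under Wiener measure, for fixed $\omega$.

\begin{lemma}\label{L:feedback}
There are constants $K$ and $C$, depending only on $d$, $L$, $M$ and $T$, such that every environment admits a unique $K$-Lipschitz field $V$ with $V_t(x)=\EE[\bar\Phi_t(x)|\mcl F_t]$. It has the following properties.
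\begin{enumerate}[(a)]
\item $V_t$ is quasi-increasing.
\item For $s\le t$, $|V_s(x)-\EE[V_t(x)|\mcl F_s]|\le C\big(\sqrt{t-s}+\EE[|Z_t-Z_s|\,|\mcl F_s]\big)$.
\item For two environments,
\[
\|(V_t-V'_t)_+\|_\infty\le C\,\EE\Big[\|(Q-Q')_+\|_\infty+\sup_{s\ge t}\|(P_s-P'_s)_+\|_\infty+\operatorname*{osc}_{[t,T]}(Z-Z')\,\Big|\,\mcl F_t\Big].
\]
\item Let $B$ be a Brownian motion for a filtration $\mcl G_t\supset\mcl F_t$, possibly on an extension of $\Omega$. Let $(X,Y)$ be $\mcl G_t$-adapted, with
\[
dX_t=F(X_t,Y_t)dt+\sqrt2\,dB_t+dZ_t,\qquad\Big|Y_t-\EE\Big[Q(X_T)+\int_t^TP_s(X_s,Y_s)ds\,\Big|\,\mcl G_t\Big]\Big|\le\epsilon.
\]
Then, with $e_t(x)=\EE[\Phi_t(x,B)|\mcl G_t]-V_t(x)$,
\[
|Y_t-V_t(X_t)|\le C\epsilon+|e_t(X_t)|+C\,\EE\Big[\int_t^T|e_s(X_s)|ds\,\Big|\,\mcl G_t\Big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $\omega$, the function $\bar\Phi_t(\cdot+Z_t)$ solves a linear backward heat equation. Its drift and source are bounded by $M$, and its terminal value is $L$-Lipschitz. By Duhamel's formula it is $K$-Lipschitz, with $K$ independent of $V$.

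For $K$-Lipschitz fields, Gr\"onwall's lemma in \eqref{Phi} shows that $\Phi_t$ is $C$-Lipschitz in $(x,\mathsf b)$, and that
\[
|\Phi_t-\Phi'_t|\le C\Big(\int_t^T\|V_s-V'_s\|_\infty ds+\|Q-Q'\|_\infty+\sup_{s\ge t}\|P_s-P_s'\|_\infty+\operatorname*{osc}_{[t,T]}(Z-Z')\Big).
\]
Thus $V\mapsto\EE[\bar\Phi_t|\mcl F_t]$ is a contraction in an exponentially weighted supremum norm. This gives $V$, and also the two-sided version of (c), without positive parts. The flow property gives $|\bar\Phi_s-\bar\Phi_t|\le C(\sqrt{t-s}+|Z_t-Z_s|)$, and (b) follows.

For (d), set $D=Y-V(X)$, and let $\hat X$ be given by \eqref{Phi} with $x=X_t$ and $\mathsf b=B$. Then $|X_s-\hat X_s|\le C\int_t^s|D_r|dr$. Hence
\[
|D_t|\le\epsilon+|e_t(X_t)|+C\,\EE\Big[\int_t^T|D_s|ds\,\Big|\,\mcl G_t\Big],
\]
and we conclude with Gr\"onwall's lemma.

It remains to prove the order properties. Take for $\mathsf b$ a Brownian motion independent of $\mcl F_T$. Then $X=\hat X$ and $Y=V(X)$ solve the system in (d) with $\epsilon=0$. Let $-\dot\lambda=L(1+2\lambda)$ with $\lambda(T)=L$, and set $\hat Y=Y+\lambda X$. In the unknowns $(X,\hat Y)$, the forward drift and the backward driver are
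\[
\hat F=F(x,\hat y-\lambda x)\qquad\text{and}\qquad\hat P=(P_s-\lambda F)(x,\hat y-\lambda x)-\dot\lambda x.
\]
By \eqref{A:MFG} and the choice of $\lambda$, both $\hat F+\Lambda x$ and $\hat P+\Lambda\hat y$ are increasing in $(x,\hat y)$ for a large constant $\Lambda$.

Write the system on $[t,t']$ in integral form, using the integrating factors $e^{\pm\Lambda s}$ and the terminal function $V_{t'}(x)+\lambda(t')x$. If $t'-t$ is smaller than a fixed constant, the Picard map is a contraction. If the terminal function is increasing, the Picard map is also order-preserving in the unknowns, the initial point, $P$, and the terminal function.

We start from the increasing function $Q(x)+Lx$ and proceed backward over finitely many such intervals. It follows that $V_t(x)+\lambda(t)x$ is increasing, which gives (a). It also follows that $V$ increases with $(P,Q)$ for fixed $Z$. Finally, (c) is obtained by comparing both environments with $(P\vee P',Q\vee Q',Z)$.
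\end{proof}

Given a random flow $\mu$, we use the environment $(P(\cdot,\cdot,\mu_t),Q(\cdot,\mu_T),Z)$, with $Z=\sqrt{2\eps}\,\sigma W$ for \eqref{MFG} and $Z=0$ for \eqref{Nplayer}. Comparison with the law of $X\vee X'$ shows that
\begin{equation}\label{dplus}
P(\cdot,\cdot,\mu)\le P(\cdot,\cdot,\mu')+L\dd^+(\mu,\mu'),\qquad Q(\cdot,\mu)\le Q(\cdot,\mu')+L\dd^+(\mu,\mu').
\end{equation}

For a solution of \eqref{MFG} we have $e=0$ in (d), so that $Y_t=V_t(X_t)$. Solutions exist by the monotone iteration of \cite{DFFN}: by (a), (c) and \eqref{dplus}, the map that sends $\mu$ to the conditional law of the responding player is increasing and continuous, and its iterates decrease when started from the flow with constant drift $M$.

In the $N$-player game, each $B^j$ is correlated with the environment, and near a shock a single player may have a macroscopic influence. Nevertheless, most players follow the feedback $V$, even on very unlikely events.

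\begin{lemma}\label{L:Nplayer}
For every compact $\mcl C\subset\mcl P$, there are numbers $\epsilon_N\to0$ such that, for every solution of \eqref{Nplayer} and every $t$,
\[
\frac1N\sum_{j=1}^N|Y^j_t-V_t(X^j_t)|\le\epsilon_N\quad\text{a.s. on }\{\mu^N_t\in\mcl C\}.
\]
\end{lemma}

\begin{proof}
Since $\dd(\mu^{N,-j},\mu^N)\le1/N$, Lemma \ref{L:feedback}(d) applies to player $j$ with $\mcl G=\mcl F$ and $\epsilon=C/N$. The corresponding error is
\[
e^j_t(x)=\EE[\Phi_t(x,B^j)-\bar\Phi_t(x)|\mcl F_t],
\]
which is bounded and $C$-Lipschitz in $x$.

Let $r_k$ be the expected Wasserstein-1 distance, on $C([0,T],\RR^d)$, between Wiener measure and the empirical measure of $k$ independent Brownian paths. By the law of large numbers, $r_k\to0$. Fix $t$ and $x$, and let $I\subset\{1,\dots,N\}$ be an $\mcl F_t$-measurable set. For every $\omega$, $\Phi_t(x,\cdot)$ is a $C$-Lipschitz function of the increments after time $t$. The increments of the $B^j$ are independent of $\mcl F_t$, and therefore
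\[
\Big|\sum_{j\in I}e^j_t(x)\Big|\le C\max_{k\le N}kr_k=o(N)\qquad\text{a.s.}
\]
We take for $I$ the set of players for which a given coordinate of $e^j_t(x)$ has a given sign, and we let $x$ range over a finite net. This shows that, for each $R$,
\[
\frac1N\sum_j\sup_{|x|\le R}|e^j_t(x)|\to0\quad\text{in }L^\infty,\text{ uniformly in }t.
\]
The players outside this ball contribute at most $C\mu^N_s(|x|>R)$ to $\frac1N\sum_j|e^j_s(X^j_s)|$. Since $F$ is bounded,
\[
\EE[\mu^N_s(|x|>R)|\mcl F_t]\le\mu^N_t(|x|>R/2)+C/R\qquad\text{for }s\ge t.
\]
We conclude by averaging the estimate of Lemma \ref{L:feedback}(d) over $j$, and sending first $N$ and then $R$ to infinity.
\end{proof}

\subsection{Selection of the equilibrium}

To apply the results of Sections \ref{sec:comp} and \ref{sec:noise}, we record the feedback on a finite grid $\mathbb G\subset\RR^d$. Let $\ell_i(y)=K\max(|y_i|,|y_+|)$. For $u=(u^{x,i})_{x\in\mathbb G,\,i\le d}$, define
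\[
f^{+,i}(y,u)=F^i\Big(y_i,\min_{x\in\mathbb G}\big(u^{x,i}+\ell_i(y-x)\big)\Big),\qquad
f^{-,i}(y,u)=F^i\Big(y_i,\max_{x\in\mathbb G}\big(u^{x,i}-\ell_i(x-y)\big)\Big).
\]
These functions satisfy \eqref{A:f}, with a Lipschitz constant $L(1+K)$ that does not depend on $\mathbb G$. A $K$-Lipschitz, quasi-increasing field $V$ satisfies $V^i(y)-V^i(x)\le\ell_i(y-x)$. Hence
\begin{equation}\label{grid}
f^-(y,V|_{\mathbb G})\le F(y,V(y))\le f^+(y,V|_{\mathbb G})\qquad\text{and}\qquad f^+(y,\cdot)\le f^-(y,\cdot)+2LK\operatorname{dist}(y,\mathbb G).
\end{equation}
For $\gamma\in C([t,T],\mcl P)$, let $V^\gamma$ be the feedback for the deterministic flow $\gamma_{s\vee t}$ with $Z=0$, and set $\Gamma_t[\gamma]=V^\gamma_t|_{\mathbb G}$. We enlarge $M$ so that it bounds all feedbacks.

\begin{lemma}\label{L:verify}
Let $\mu^n$ be an approximating sequence for $\mu_0$, with feedbacks $V^n$. Set $U^n=V^n|_{\mathbb G}$ and $\beta^n=F(\cdot,V^n)$. Then (H1)--(H4) hold for $(f^+,\Gamma)$, and the mirror conditions hold for $(f^-,\Gamma)$. Moreover, $\varrho$ and $R$ can be chosen so that $\PP(\ip\varrho{\mu^n_0}\le R)\to1$.
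\end{lemma}

\begin{proof}
The measures $\EE\mu^n_0$ are tight, so we can choose $\varrho$ with $\sup_n\EE\ip{\varrho^2}{\mu^n_0}<\infty$. Then $\ip\varrho{\mu^n_0}\to\ip\varrho{\mu_0}$ in probability, and any $R$ larger than the limit will do.

Condition (H1) follows from It\^o's formula. For \eqref{MFG}, it holds with the first form of $A$ and $e^\varphi=O(\eps_n)$. For \eqref{Nplayer}, it holds with the second form of $A$ and $\eps_n=1/N_n$, and $e^\varphi$ is controlled by Lemma \ref{L:Nplayer}.

Condition (H2) is \eqref{grid}, and (H3) is Lemma \ref{L:feedback}(b). Finally, (H4) holds with $\mcl O=\{(s,\mu):\dd^+(\mu,\gamma_{s\vee t})<r\}$ and $r$ small. This follows from Lemma \ref{L:feedback}(c), \eqref{dplus}, and the continuity in time of $V^\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:MFG}]
(a) Let $\zeta$ and $\zeta'$ belong to the supports of the limit laws of approximating sequences for $\mu_0$ and $\mu_0+a$ respectively. The two sequences need not be of the same kind.

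We choose the parameters in the following order. First take $w>0$ such that $\delta(0)\le a$, where $\delta$ is the function in \eqref{shift} for the Lipschitz constant $L(1+K)$. Next let $\epsilon>0$ be small compared to $w$. Then choose a cube such that any solution of $dX_s=\xi(s,X_s)ds+\sqrt2\,dB_s$, with $|\xi|\le M+w$ and $X_0\sim\mu_0$, stays in the cube with probability at least $1-\epsilon$. Finally, using \eqref{grid}, choose $\mathbb G$ so that $f^+\le f^-+w$ on the cube.

Let $\mcl K$ be the closure of the set of points reached by pairs issued from $(0,\mu_0,\mu_0+a)$. By Lemma \ref{L:traj}(b), it is compact and invariant. Realize such a pair by two diffusions $X$ and $X'$ driven by the same Brownian motion, with $X'_0=X_0+a$. By \eqref{shift} and Kamke's theorem, $X'\ge X+\delta$ on the event that $X$ stays in the cube. Therefore
\[
\dd^+(\mu,\mu')\le\epsilon\qquad\text{for all }(t,\mu,\mu')\in\mcl K.
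\]
By Lemma \ref{L:feedback}(c) and \eqref{dplus}, every pair in $\mcl K$ satisfies $\Gamma_t[\gamma]\le\Gamma_t[\gamma']+C\epsilon<\Gamma_t[\gamma']+w$.

By Lemma \ref{L:verify} and Theorem \ref{T:noise}(a), the upper limit $\bar u$ of the first sequence is a subsolution for $(f^+,\Gamma)$, and the lower limit $\underline u$ of the second is a supersolution for $(f^-,\Gamma)$. Theorem \ref{T:comp} provides a pair $(\gamma,\gamma')$ issued from $(0,\mu_0,\mu_0+a)$, made of an upper path for $\bar u$ and a lower path for $\underline u$. Theorem \ref{T:noise}(b) and its mirror statement give $\zeta_t\le\gamma_t$ and $\gamma'_t\le\zeta'_t$. Hence $\dd^+(\zeta_t,\zeta'_t)\le\epsilon$, and we let $\epsilon\to0$.

(b) Choose $\zeta^a\in\mcl S(\mu_0+a)$ for every $a$, and set $\varphi_0(x)=\sum_i\arctan x_i$. By part (a), the function $a\mapsto\int_0^T\ip{\varphi_0}{\zeta^a_t}dt$ is increasing, so it is continuous outside a countable set.

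Let $a$ be a point of continuity and let $\zeta\in\mcl S(\mu_0+a)$. Then $\zeta^{a-r}\le\zeta\le\zeta^{a+r}$ for every $r>0$. If $\varphi\in C_c^\infty$, the functions $C_\varphi\varphi_0\pm\varphi$ are increasing for some constant $C_\varphi$, and so
\[
\int_0^T|\ip\varphi{\zeta_t-\zeta^{a-r}_t}|\,dt\le C_\varphi\int_0^T\ip{\varphi_0}{\zeta^{a+r}_t-\zeta^{a-r}_t}\,dt\to0\qquad\text{as }r\to0.
\]
This determines $\zeta$, so $\mcl S(\mu_0+a)=\{\zeta^a\}$. By tightness, every approximating sequence for $\mu_0+a$ converges to $\zeta^a$ in probability.

By Lemma \ref{L:feedback}(c), applied in both directions, $\EE\|V^n_t-V^{\zeta^a}_t\|_\infty\to0$. Passing to the limit in (H1), we find that $\zeta^a$ solves the Fokker--Planck equation with the bounded Lipschitz drift $F(\cdot,V^{\zeta^a})$. It is therefore the flow of laws of the corresponding diffusion $X$, and $(X,V^{\zeta^a}(X))$ solves \eqref{MFG} with $\eps=0$.
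\end{proof}

\begin{thebibliography}{99}
\bibitem{AFP} L. Ambrosio, N. Fusco, and D. Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.
\bibitem{BP} G. Barles and B. Perthame. Discontinuous solutions of deterministic optimal stopping time problems. \emph{RAIRO Mod\'el. Math. Anal. Num\'er.} 21 (1987), 557--579.
\bibitem{BS} G. Barles and P. E. Souganidis. A new approach to front propagation problems: theory and applications. \emph{Arch. Rational Mech. Anal.} 141 (1998), 237--296.
\bibitem{BN} H. Berestycki and L. Nirenberg. On the method of moving planes and the sliding method. \emph{Bol. Soc. Brasil. Mat.} 22 (1991), 1--37.
\bibitem{BLL} C. Bertucci, J.-M. Lasry, and P.-L. Lions. Some remarks on mean field games. \emph{Comm. Partial Differential Equations} 44 (2019), 205--227.
\bibitem{BB} S. Bianchini and A. Bressan. Vanishing viscosity solutions of nonlinear hyperbolic systems. \emph{Ann. of Math.} 161 (2005), 223--342.
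\bibitem{BFP} K. Burdzy, D. M. Frankel, and A. Pauzner. Fast equilibrium selection by rational players living in a changing world. \emph{Econometrica} 69 (2001), 163--189.
\bibitem{CDLL} P. Cardaliaguet, F. Delarue, J.-M. Lasry, and P.-L. Lions. \emph{The master equation and the convergence problem in mean field games}. Princeton University Press, 2019.
\bibitem{CDFP} A. Cecchin, P. Dai Pra, M. Fischer, and G. Pelino. On the convergence problem in mean field games: a two state model without uniqueness. \emph{SIAM J. Control Optim.} 57 (2019), 2443--2466.
\bibitem{CD} A. Cecchin and F. Delarue. Selection by vanishing common noise for potential finite state mean field games. \emph{Comm. Partial Differential Equations} 47 (2022), 89--168.
\bibitem{CDi} A. Cecchin and J. Dianetti. Convergence for linear quadratic potential mean field games. arXiv:2602.14842.
\bibitem{DLM} G. Dal Maso, P. G. LeFloch, and F. Murat. Definition and weak stability of nonconservative products. \emph{J. Math. Pures Appl.} 74 (1995), 483--548.
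\bibitem{DJS} S. Daudin, J. Jackson, and B. Seeger. A selection principle for submodular potential mean field games. arXiv:2612.15559.
\bibitem{De} F. Delarue. On the existence and uniqueness of solutions to FBSDEs in a non-degenerate case. \emph{Stochastic Process. Appl.} 99 (2002), 209--286.
\bibitem{DF} F. Delarue and R. Foguen Tchuendom. Selection of equilibria in a linear quadratic mean-field game. \emph{Stochastic Process. Appl.} 130 (2020), 1000--1040.
\bibitem{DFFN} J. Dianetti, G. Ferrari, M. Fischer, and M. Nendel. Submodular mean field games: existence and approximation of solutions. \emph{Ann. Appl. Probab.} 31 (2021), 2538--2566.
\bibitem{FMP} D. M. Frankel, S. Morris, and A. Pauzner. Equilibrium selection in global games with strategic complementarities. \emph{J. Econom. Theory} 108 (2003), 1--44.
\bibitem{FP} D. M. Frankel and A. Pauzner. Resolving indeterminacy in dynamic settings: the role of shocks. \emph{Quart. J. Econ.} 115 (2000), 285--304.
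\bibitem{Gi} Y. Giga. Viscosity solutions with shocks. \emph{Comm. Pure Appl. Math.} 55 (2002), 431--480.
\bibitem{Gr} P. J. Graber. A ``trembling hand perfect'' equilibrium for a certain class of mean field games. arXiv:2506.11868.
\bibitem{GM} P. J. Graber and A. R. M\'esz\'aros. On some mean field games and master equations through the lens of conservation laws. arXiv:2208.10360.
\bibitem{HS} J. C. Harsanyi and R. Selten. \emph{A general theory of equilibrium selection in games}. MIT Press, 1988.
\bibitem{La} D. Lacker. A general characterization of the mean field limit for stochastic differential games. \emph{Probab. Theory Related Fields} 165 (2016), 581--648.
\bibitem{LS} P.-L. Lions and B. Seeger. Linear and nonlinear transport equations with coordinate-wise increasing velocity fields. arXiv:2307.05819.
\bibitem{MZ} C. Mou and J. Zhang. Minimal solutions of master equations for extended mean field games. \emph{J. Math. Pures Appl.} 184 (2024).
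\bibitem{V} A. I. Vol'pert. The spaces $BV$ and quasilinear equations. \emph{Mat. Sb.} 73 (1967), 255--302.
\end{thebibliography}

\end{document}
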